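\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\bD}{\mathbf D}
\newcommand{\bT}{\mathbf T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
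\newcommand{\ee}{\varepsilon}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\Knum}{K_{\mathrm{num}}}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{Stability conditions on products with a curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Macr\`{\i} proved that the stability manifold of a smooth projective curve $C$ of positive genus is $\CC\times\HH$. We extend his theorem to $Y\times C$, for an arbitrary smooth projective variety $Y$. For the K\"unneth lattice, the whole stability manifold of $Y\times C$ is biholomorphic to the bundle of unit balls, for Bridgeland's norm, in the tangent bundle of the stability manifold of $Y$. The same holds for admissible subcategories, hence for quiver sheaves on $C$. We deduce this from a classification of the stability conditions on any variety fibred over $C$.
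\end{abstract}

\maketitle

\section{Introduction}

Bridgeland \cite{Bri} attached to a triangulated category a complex manifold of stability conditions, and computed it for elliptic curves. Macr\`{\i} \cite[Theorem 2.7]{Mac} did so for every smooth projective curve $C$ of positive genus: $\Stab(C)\cong\widetilde{GL^+(2,\RR)}\cong\CC\times\HH$.

His theorem has since been extended to several situations in which the fibres over the curve, or over an abelian variety, are of a special kind. If the Albanese morphism is finite, then all stability conditions are geometric \cite{FLZ}, and for surfaces this determines the manifold \cite{Del,Rek}. Holomorphic triples on $C$ are treated in \cite{MRR}. Dutta and Vilches \cite{DV} describe the stability conditions on ruled surfaces over $C$, and prove contractibility for all surfaces smooth over $C$.

Less is known for an arbitrary fibre $Y$. Liu \cite{Liu} constructs stability conditions on $Y\times C$ from a rational one on $Y$. In the other direction, stability conditions on $Y\times C$ restrict to the fibres \cite{LMP}. They are determined by these restrictions and the central charge \cite[\S5]{Hom}, and the latter paper also lifts continuous families from $Y$ to products with suitable curves. These results do not say which stability conditions occur on $Y\times C$.

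We determine all of them. A tangent vector to $\Stab(Y)$ at $\tau$ is a linear form $U$ on the lattice $\Gamma$ of classes, and its norm $\|U\|_\tau$ is the supremum of $|U(A)/Z_\tau(A)|$ over the semistable objects $A$. Our main result, Theorem \ref{thm:product}, is a biholomorphism
\[
\Stab(Y\times C)\ \cong\ \{(\tau,U)\ :\ \tau\in\Stab(Y),\ \|U\|_\tau<1\}.
\]
There is no hypothesis on $Y$, and all connected components are included. In particular the left-hand side does not depend on $C$ and is homotopy equivalent to $\Stab(Y)$. When $Y$ is a point we get $\CC$ times a disc, which is Macr\`{\i}'s manifold. One may replace $D(Y)$ by any admissible subcategory, and $C$ by a product of curves (Corollary \ref{cor:poly}).

The left-hand side is taken for the K\"unneth lattice $\Gamma\oplus\Gamma$. For $\Gamma=\Knum(Y)$ this is the full numerical lattice of $Y\times C$ whenever $Y$ has no odd cohomology or $C$ is very general. In the remaining cases we show that the manifold for the full lattice is homotopy equivalent to a union of components of $\Stab(Y)$, which contains all those with a mass--Hom bound (Theorem \ref{thm:full}). We do not know whether it always contains the others.

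\medskip

Section \ref{sec:stab} fixes the notation and gives three descriptions of the ball bundle. In Section \ref{sec:fib} we classify the stability conditions on an arbitrary fibration over $C$ in terms of families of semistable objects on the fibres (Theorem \ref{thm:fib}). Section \ref{sec:prod} makes this explicit for products, and Section \ref{sec:ex} contains examples.

Several tools are borrowed. The use of $\Pic^0$ comes from \cite{Pol,FLZ,Li26}, local hearts from \cite{AP}, relative Harder--Narasimhan filtrations from \cite{BLM}, and the tilting construction from \cite{Liu}. Varying only the real part of a central charge is a device of \cite{Bay,Li25}. What allows us to reach every stability condition is Lemma \ref{lem:key}, which turns the openness of a set of positive central charges into the support property.

\section{Stability conditions and their deformations}\label{sec:stab}

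Let $\bD$ be an essentially small triangulated category, and let $v:K(\bD)\to\Lambda$ be a surjection onto a free abelian group of finite rank. Fix a Euclidean norm on $\Lambda_\RR$, and give $\Lambda^\vee:=\Hom(\Lambda,\CC)$ the operator norm.

\begin{definition}
A \emph{pre-stability condition} $\sigma=(Z,\cP)$ consists of $Z\in\Lambda^\vee$ and a slicing $\cP$ in the sense of \cite{Bri}, with $Z(E)\in\RR_{>0}e^{i\pi\phi}$ for $0\ne E\in\cP(\phi)$. It is a \emph{stability condition} if it has the \emph{support property}: for some constant $\kappa$, all semistable objects satisfy $\|v(E)\|\le\kappa|Z(E)|$. A \emph{support form} for $\sigma$ is a quadratic form on $\Lambda_\RR$ which is nonnegative on semistable classes and negative definite on $\ker Z$.
\end{definition}

We write $\Stab(\bD)$ for the space of stability conditions, HN for Harder--Narasimhan, and $\phi^\pm(E)$ and $m_\sigma(E)$ for the extreme phases and the mass. In \cite{Mac} local finiteness is used instead of the support property. On a curve the two give the same space, by the results there.

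\begin{theorem}[{\cite[Theorem 1.2]{Bri}, \cite[Proposition A.5]{BMS}}]\label{thm:def}
The map $\Stab(\bD)\to\Lambda^\vee$ is a local homeomorphism. Let $q$ be a support form for $\sigma=(Z,\cP)$, and let $\Omega$ be the component containing $Z$ of the set of central charges on whose kernel $q$ is negative definite. Then the component of the preimage of $\Omega$ containing $\sigma$ is a covering of $\Omega$, and $q$ is a support form at all of its points.
\end{theorem}

Taking $q=\kappa^2|Z|^2-\|\cdot\|^2$, we see that the open ball of radius $1/\kappa$ about $Z$ lifts to $\Stab(\bD)$, and that $\kappa$ can be chosen locally bounded.

\begin{remark}\label{rmk:facts}
We use the following standard facts.

(a) Stability of a given object is an open condition \cite[Proposition 3.3]{BM11}. The masses for two points of the same component have bounded ratio \cite[\S8]{Bri}. The mass is subadditive on exact triangles \cite[Proposition 3.3]{Ike}.

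(b) If $\im(e^{-i\pi\phi}Z)$ is constant along a path, then so is the heart $\cP((\phi,\phi+1])$. Indeed, the condition $E\in\cP(\le\phi)$ is closed. It is also open along the path, since the stable factors of $E$ remain stable and those of phase $\phi$ keep their phase.

(c) Call $Z$, or $\sigma$, \emph{rational} if $Z(\Lambda)\subset\QQ(i)$. Rational points are dense. The phases of their semistable objects lie in the countable set $\Phi$ of those $\phi$ for which $\RR_{>0}e^{i\pi\phi}$ meets $\QQ(i)$. For rational $\sigma$ and $\phi\in\Phi$, the heart $\cP((\phi-1,\phi])$ is noetherian \cite[Proposition 5.0.1]{AP}. Conversely, a rational stability function on a noetherian heart defines a pre-stability condition \cite[Proposition 4.10]{MS}. All hearts in this paper are hearts of bounded $t$-structures.
\end{remark}

\begin{lemma}[cf.\ \cite{Bri,FLZ}]\label{lem:comp}
Let $(Z,\cP)$ and $(Z,\cP')$ be pre-stability conditions with $\cP(\phi)\subset\cP'([\phi-1,\phi+1])$ and $\cP'(\phi)\subset\cP([\phi-1,\phi+1])$ for all $\phi$. Then $\cP=\cP'$.
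\end{lemma}
\begin{proof}
Let $E\in\cP(\phi)$, and take a triangle $A\to E\to B$ with $A\in\cP'((\phi,\phi+1])$ and $B\in\cP'(\le\phi)$. Since $B[-1]\in\cP(\le\phi)$, we have $A\in\cP((\phi-1,\phi])$. If $A\neq0$, then $Z(A)$ lies in two disjoint half-planes. So $A=0$, and $\cP(\le\phi)\subset\cP'(\le\phi)$ for all $\phi$. We conclude by symmetry.
\end{proof}

\subsection{The ball bundle}

We write $\tau=(Z_\tau,\cQ)$. Consider the following subsets of the tangent bundle $\Stab(\bD)\times\Lambda^\vee$, where $A$ runs over the $\tau$-semistable objects:
\begin{align*}
B\Stab(\bD)&:=\{(\tau,U):\ \|U\|_\tau:=\textstyle\sup_A|U(A)/Z_\tau(A)|<1\},\\
T^+\Stab(\bD)&:=\{(\tau,W):\ \textstyle\inf_A\im\big(W(A)/Z_\tau(A)\big)>0\}.
\end{align*}
Let $\Disc^n\Stab(\bD)$ be the space of continuous maps from the closed unit polydisc of $\CC^n$ to $\Stab(\bD)$ whose central charge is a polynomial of degree at most one in each variable. We give it the compact-open topology. As the polydisc is compact, taking the coefficients of the polynomial is a local homeomorphism to $(\Lambda^\vee)^{2^n}$.

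\begin{proposition}\label{pro:ball}
The sets $B\Stab(\bD)$ and $T^+\Stab(\bD)$ are open. For a disc $\gamma$ with central charge $Z+\lambda U$, the rules $\gamma\mapsto(\gamma(0),U)$ and $\gamma\mapsto(\gamma(1),i(Z-U))$ define biholomorphisms
\[
B\Stab(\bD)\ \cong\ \Disc^1\Stab(\bD)\ \cong\ T^+\Stab(\bD).
\]
\end{proposition}
\begin{proof}
For $\ee>0$ put $q_\ee=|Z|^2-|U|^2-\ee\|\cdot\|^2$. This form is negative definite on $\ker(Z+\lambda U)$ whenever $|\lambda|\le1$. If $Z_\tau=Z$, the support property shows that $(\tau,U)\in B\Stab(\bD)$ exactly when some $q_\ee$ is a support form for $\tau$. If $Z_\tau=Z+U$ and $W=i(Z-U)$, then $\im(W\overline{Z_\tau})=|Z|^2-|U|^2$. So the same condition characterizes $(\tau,W)\in T^+\Stab(\bD)$.

By Theorem \ref{thm:def} this condition is open, since after a small change of $Z$ and $U$ the new $q_{\ee/2}$ dominates the old $q_\ee$. By the same theorem, a point of either set comes from a unique disc, and $q_\ee$ is a support form along the whole disc. It remains to prove that every disc satisfies $\|U\|_{\gamma(0)}<1$.

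Suppose not. After multiplying $U$ by a scalar of modulus at most one, we have $\|U\|_{\gamma(0)}=1$, and there are $\gamma(0)$-semistable objects $A_j$ with $U(A_j)/Z(A_j)\to-1$. Applying the above to $rU$ and letting $r\to1^-$, we get $|U|\le|Z|$ on the $\gamma(s)$-semistable objects for $0\le s<1$. By openness of stability this holds on the $\gamma(1)$-stable objects. There it reads $\re\big(Z/(Z+U)\big)\ge1/2$, so it extends to the $\gamma(1)$-semistable objects. Hence
\[
q=\re\big((Z+U)\overline Z\big)-\ee\|\cdot\|^2
\]
is a support form for $\gamma(1)$ if $\ee$ is small. On $\ker(Z+sU)$ it equals $-s(1-s)|U|^2-\ee\|\cdot\|^2$, which is negative definite for $s\in[0,1]$. So $q$ is a support form for $\gamma(0)$. But $q(A_j)<0$ for large $j$, a contradiction.
\end{proof}

\section{Fibrations and local hearts}\label{sec:fib}

From now on varieties are smooth, projective and connected over $\CC$, functors are derived, and class maps factor through the numerical Grothendieck group $\Knum$. The curve $C$ has genus $g\ge1$. ``Almost all'' points of $C$ means all but finitely many.

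Let $f:X\to C$ be surjective. Let $\bD\subset D(X):=D^b(\mathrm{Coh}\,X)$ be an admissible subcategory preserved by tensoring with $f^*D(C)$. We omit $f^*$ and write $E|_x:=E\otimes\cO_x\in\bD$. An object is \emph{torsion} if it is supported on finitely many fibres. Torsion objects form a triangulated subcategory $\bD_0$, and their classes form a subgroup $\Lambda_0\subset\Lambda$, which we use as the lattice of $\bD_0$.

We assume that $v(E|_x)=Nv(E)$ for an endomorphism $N$ of $\Lambda$ and all $x$. This holds for $\Lambda=\Knum(\bD)$. Then $N\Lambda\subset\Lambda_0$ and $N\Lambda_0=0$, and a line bundle of degree $n$ on $C$ acts on $\Lambda$ by $1+nN$.

Put $\sHom_C(E,F):=f_*\sHom(E,F)\in D(C)$. Its hypercohomology is $\Hom^\bullet(E,F)$, and it is the direct sum of its shifted cohomology sheaves. For an effective divisor $D$ on $C$ let $s_D:E(-D)\to E$ be the natural map. Then $E$ is torsion if and only if some $s_D$ vanishes on $E$. For the ``only if'' part, note that some $s_D$ kills $\sHom_C(E,E)$.

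\subsection{Families of semistable objects}

\begin{definition}
A heart in $\bD$ is \emph{local} if it is preserved by tensoring with line bundles of $C$. Let $\tau=(Z_\tau,\cQ)\in\Stab(\bD_0)$.

(i) A \emph{family} of phase $\psi$ is a nonzero $F\in\bD$ with $F|_x\in\cQ(\psi)$ for all $x$.

(ii) We say that $\tau$ \emph{spreads out} if it is rational and, for every $\phi\in\Phi$, there is a noetherian local heart $\cA_\phi\subset\bD$ containing $\cQ((\phi-1,\phi])$.
\end{definition}

All the objects $F|_x$ of a family have the same class, so none of them is zero.

\begin{lemma}\label{lem:local}
Suppose that $\tau$ spreads out. Let $\phi\in\Phi$, and let $H^j$ denote cohomology for $\cA_\phi$.
\begin{enumerate}
\item We have $\cA_\phi\cap\bD_0=\cQ((\phi-1,\phi])$, and this is closed under subobjects and quotients in $\cA_\phi$.
\item Every $G\in\cA_\phi$ has a subobject $F$ such that $G/F$ is torsion and $F|_x\in\cA_\phi$ for all $x$. Hence, for $E\in\bD$, we have $H^j(E|_x)\cong H^j(E)|_x$ for almost all $x$.
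\item If $H^j(E|_x)=0$ for one $x$, then $H^j(E)$ is torsion. If this holds for all $x$, then $H^j(E)=0$.
\item If $E|_x\in\cQ(\phi)$ for one $x$, then this holds for almost all $x$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Since the heart is local, the vanishing of $s_D$ passes to cohomology objects, subobjects and quotients. So $\cA_\phi\cap\bD_0$ is a heart in $\bD_0$, and two nested hearts are equal.

(2) Let $T\subset G$ be the largest torsion subobject, and choose $D$ with $s_D=0$ on $T$. The kernel and cokernel of $s_D:G(-D)\to G$ are the cohomology objects of $G\otimes\cO_D$, so they are torsion. The image is therefore $F\cong(G/T)(-D)$. It has no torsion subobject, so every $s_x$ is injective on $F$, which means that $F|_x\in\cA_\phi$.

(3) Let $G=H^j(E)$ and let $T$ be as above. The cokernel of $s_x$ on $G$ embeds in $H^j(E|_x)$. So $s_x$ is surjective on $G$ and bijective on $G/T$, and $(G/T)|_x=0$. Then every $(G/T)|_y$ is an object of $\cQ((\phi-1,\phi])$ of class zero, hence zero. Thus $G=T$. If all $s_x$ are surjective on $T$, then so are all $s_D$, and $T=0$.

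(4) By (2) and (3), $E|_y\in\cQ((\phi-1,\phi])$ for almost all $y$. It has the class of $E|_x$, so it lies in $\cQ(\phi)$.
\end{proof}

By (3), the aisle of $\cA_{\phi+1}$ is
\[
\bD^{>\phi}=\{E:\ E|_x\in\cQ(>\phi)\text{ for all }x\}.
\]
So the hearts are unique and their aisles are nested. Also by (3), a family of phase in $(\phi-1,\phi]$ belongs to $\cA_\phi$.

\begin{proposition}\label{pro:HN}
Suppose that $\tau$ spreads out. Every $E\in\bD$ has a filtration $0=E_0\to\dots\to E_m=E$ whose factors $G_j$ are families or semistable torsion objects, of phases $\psi_1\ge\dots\ge\psi_m$. If $E\in\cA_\phi$, one can take all $\psi_j\in(\phi-1,\phi]$, and then the $E_j$ are subobjects of $E$.
\end{proposition}
\begin{proof}
For $\phi\in\Phi$ let $E^{>\phi}\in\bD^{>\phi}$ be the truncation of $E$. By Lemma \ref{lem:local} (2), $E^{>\phi}|_x$ is the corresponding truncation of $E|_x$ for almost all $x$. As $\Phi$ is countable, one point $x$ works for all $\phi$. Choose $\phi_0>\dots>\phi_l$ in $\Phi$, with gaps at most one, so that $E^{>\phi_0}=0$, $E^{>\phi_l}=E$, and all HN phases of $E|_x$ occur. If $E\in\cA_\phi$, take $\phi_0=\phi$ and $\phi_l=\phi-1$.

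The cone $G$ of $E^{>\phi_k}\to E^{>\phi_{k+1}}$ lies in $\cA_{\phi_k}\cap\bD^{>\phi_{k+1}}$, and $G|_x\in\cQ(\phi_k)$. Let $F\subset G$ be as in Lemma \ref{lem:local} (2). Every $F|_y$ lies in $\cQ((\phi_k-1,\phi_k])$ and has the class of $G|_x$. So $F$ is zero or a family of phase $\phi_k$. The torsion object $G/F$ lies in $\cA_{\phi_k}\cap\bD^{>\phi_{k+1}}$, hence in $\cQ((\phi_{k+1},\phi_k])$. Refining by its HN filtration gives the result.
\end{proof}

\subsection{Constant fibrations}\label{sub:const}

Let $\bT\subset D(Y)$ be admissible, with lattice $\Gamma$. Let $\bT_C\subset D(Y\times C)$ be the thick subcategory generated by the $A\boxtimes\cK$, with $A\in\bT$ and $\cK\in D(C)$. It is admissible \cite{Kuz}. Let $p:Y\times C\to Y$ be the projection and $i_x:Y\to Y\times C$ the fibre over $x$. The \emph{K\"unneth lattice} of $\bT_C$ is $\Gamma\oplus\Gamma$, with
\[
v(E)=(a,b):=\big(v(i_x^*E),\,v(p_*E)\big),\qquad N(a,b)=(0,a).
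\]
In this subsection $\bD=\bT_C$, and we identify $\Lambda_0$ with $\Gamma$ by $p_*$.

\begin{theorem}[{\cite{AP}, \cite[Theorem 3.3.6]{Pol}, \cite[Theorem 5.7]{BLM}}]\label{thm:AP}
Let $\cB\subset\bT$ be a noetherian heart and $L$ an ample line bundle on $C$. Then $\{E\in\bT_C:\ p_*(E\otimes L^n)\in\cB\text{ for }n\gg0\}$ is a noetherian local heart, independent of $L$.
\end{theorem}

\begin{lemma}\label{lem:const}
For $\tau\in\Stab(\bD_0)$ and $x\in C$, the categories $\cQ_x(\phi)=\{A:\ i_{x*}A\in\cQ(\phi)\}$ define a stability condition $\tau_x$ on $\bT$. Call $\tau$ \emph{constant} if $\tau_x$ does not depend on $x$. The constant $\tau$ form a union of components of $\Stab(\bD_0)$, which $\tau\mapsto\tau_x$ identifies with $\Stab(\bT)$. A rational $\tau$ spreads out if and only if it is constant, and then the $\cA_\phi$ are the hearts of Theorem \ref{thm:AP}.
\end{lemma}
\begin{proof}
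The category $\bD_0$ is the orthogonal sum of its parts supported on single fibres. Let $E$ be stable and supported over $x$. Under $E(-x)\cong E$ the map $s_x$ is a nilpotent endomorphism, so it vanishes, and $E|_x\cong E\oplus E[1]$. Since $E|_x=i_{x*}i_x^*E$, it is also isomorphic to $i_{x*}p_*(E|_x)\cong E'\oplus E'[1]$, where $E'=i_{x*}p_*E$. By the Krull--Schmidt property $E\cong E'$.

Thus $\cQ(\phi)$ is generated under extensions by the $i_{x*}\cQ_x(\phi)$, and $p_*$ takes the HN filtration of $i_{x*}A$ to a HN filtration of $A$ for $\cQ_x$. As $i_{x*}$ is faithful, $\tau_x$ is a stability condition, and the $\tau_x$ together determine $\tau$. The maps $\tau\mapsto\tau_x$ are continuous and preserve central charges. So they are local homeomorphisms, and the locus where they agree is a union of components.

Suppose that $\tau$ spreads out. Lemma \ref{lem:local} (4), applied to objects $A\boxtimes\cO_C$, shows that a HN filtration for $\tau_x$ is one for $\tau_y$, for almost all $y$. Comparing any two points with a general $y$, we see that $\tau$ is constant.

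Conversely, let $(Z',\cQ')\in\Stab(\bT)$ be rational. For $\phi\in\Phi$, Theorem \ref{thm:AP} gives a heart $\cA_\phi$ from $\cQ'((\phi-1,\phi])$. Being local, its $t$-structure restricts to $\bD_0$. There $E\otimes L\cong E$, so $p_*$ is $t$-exact on $\bD_0$, and it kills no nonzero object of $\bD_0$. Hence $\cQ(\phi):=\{E\in\bD_0:\ p_*E\in\cQ'(\phi)\}$ is a slicing: one filters $E$ by truncating at the HN phases of $p_*E$. We obtain a constant $\tau$ which spreads out and has the same support constant $\kappa$ as $(Z',\cQ')$. Lifting the balls of radius $1/\kappa$ about rational points, we reach all of $\Stab(\bT)$.
\end{proof}

\subsection{Restriction to the fibres}

We return to a general $\bD$. Call a pre-stability condition \emph{invariant} if it is fixed by $\Pic^0(C)$. For $\bD=D(X)$ the next lemma is a case of \cite[Theorem 3.5.1]{Pol}.

\begin{lemma}
Every $\sigma\in\Stab(\bD)$ is invariant.
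\end{lemma}
\begin{proof}
Invariance is a closed condition, so let $\sigma$ be rational. Let $A\in\cP(\phi)$ and $x\in C$. The object $(A(-x)\boxtimes\cO_C)\otimes(f\times\mathrm{id})^*\cO(\Delta)$ of $\bD_C$ restricts to $A(y-x)$ over $y$. By Lemma \ref{lem:const} for $\bT=\bD$, and Lemma \ref{lem:local} (4), we have $A(y-x)\in\cP(\phi)$ for almost all $y$.

Now fix $x'$, and apply this also to the HN factors of $A(x'-x)$ and the point $x'$. For almost all $y$, tensoring with $\cO(y-x')$ takes the HN filtration of $A(x'-x)$ to that of $A(y-x)$, with the same phases. So $A(x'-x)\in\cP(\phi)$. The $\cO(x'-x)$ generate $\Pic^0(C)$.
\end{proof}

The following lemma plays the role that \cite[Lemma 7.2]{GKR} has in \cite{Mac}. For (1) and (2) compare \cite{Li26,LMP}.

\begin{lemma}\label{lem:res}
Let $\sigma=(Z,\cP)$ be an invariant pre-stability condition.
\begin{enumerate}
\item If $E\in\cP(\phi)$, then $E|_x\in\cP([\phi,\phi+1])$.
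\item The HN factors of a torsion object are torsion. So $\sigma$ restricts to a pre-stability condition $\rho(\sigma)$ on $\bD_0$.
\item If $E|_x\in\cP(\le\phi)$ for all $x$, then $E\in\cP(\le\phi)$. If $E|_x\in\cP(\ge\phi)$ for all $x$, then $E\in\cP(\ge\phi-1)$. The same holds with strict inequalities.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $A\in\cP(>\phi)$ and $B\in\cP(\le\phi)$, and write $\cK=\sHom_C(A,B)=\bigoplus\cK^j[-j]$. By invariance $H^{\le0}(C,\cK\otimes\xi)=0$ for all $\xi\in\Pic^0(C)$. So $\cK^0$ is locally free, and for $j<0$ all the $\cK^j\otimes\xi$ are acyclic. As $g\ge1$, the curve embeds in its Jacobian, and there such a $\cK^j$ has zero Fourier--Mukai transform. Hence $\cK^j=0$ for $j<0$, by \cite{Muk}.

It follows that $\Hom(A|_x,B)=\Hom(\cO_x,\cK)=0$. This group is also $\Hom(A[1],B|_x)$, because $\cO_x^\vee=\cO_x[-1]$. Letting $\phi$ vary, we get (1).

If $A\to E\to B$ is a triangle with $E$ torsion, then $B\cong A[1]$ over a nonempty affine open subset of $C$. There the identity of $A$ is a section of $\cK^{-1}=0$. So $A$ is torsion, which gives (2).

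For (3), let $A\in\cP(>\phi)$. The fibres $\Hom^\bullet(A,E|_x)$ of $\sHom_C(A,E)$ are concentrated in positive degrees. Hence so is $\sHom_C(A,E)$, and $\Hom(A,E)=0$. The second assertion follows in the same way, since the fibres of $\sHom_C(E,B)$ are $\Hom^\bullet(E|_x[-1],B)$. The strict cases are identical.
\end{proof}

\begin{proposition}\label{pro:spread}
If $\sigma\in\Stab(\bD)$ is rational, then $\rho(\sigma)$ spreads out.
\end{proposition}
\begin{proof}
After multiplying $Z$ by an element of $\QQ(i)$, it is enough to construct $\cA_1$. Let $\cB=\cP((0,1])$, fix $x$, and write $E(n)=E(nx)$. For $n\ge0$, Lemma \ref{lem:res} (1) and the triangle $E(-n)\to E\to E\otimes\cO_{nx}$ give
\[
\cP(\phi)(n)\subset\cP([\phi,\phi+1]),\qquad \cP(\phi)(-n)\subset\cP([\phi-1,\phi]).
\]
So the heart $\cB(-n)$ is the tilt $\langle\cF_n,\cT_n[-1]\rangle$ at a torsion pair in $\cB$, and the classes $\cT_n=\{E\in\cB:\ E(n)\in\cP(>1)\}$ increase with $n$. Since $\cB$ is noetherian, $(\bigcup\cT_n,\bigcap\cF_n)$ is a torsion pair. Its tilt is
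\[
\cA=\{E:\ E(n)\in\cB\text{ for }n\gg0\}\subset\cP((-1,1]).
\]
This heart is local by invariance, and it contains $\cB\cap\bD_0$. We must show that it is noetherian.

Put $d=\im Z$ and $r=\im Z\circ N$. On an object of $\cA$ we have $d+nr\ge0$ for $n\gg0$. So $r\ge0$, and $d\ge0$ if $r=0$. Let $E_0\to E_1\to\cdots$ be epimorphisms in $\cA$, with kernels $K_j\subset E_j$. After a twist $E_0\in\cB$. Then all $E_j$ lie in $\cB$, because $K_j[1]\in\cP(>0)$. The values of $r$ and $d$ are discrete, so for large $j$ we get first $r(K_j)=0$ and then $d(K_j)=0$. Thus $K_j(n)\in\cP(1)$ for $n\gg0$. We claim that such a $K_j$ is torsion. Then $K_j\in\cB$, the maps are eventually epimorphisms in $\cB$, and the chain stabilizes.

To prove the claim, suppose that $K$ is not torsion and that $K,K(1)\in\cP(1)$. For every $y$, the image of $K\to K(y)$ in the finite length category $\cP(1)$ is not torsion. So $K$ and $K(1)\otimes\cO(y-x)$ have a common stable factor which is not torsion. Since the $\cO(y-x)$ are distinct, some such factor $S$ satisfies $S\otimes\xi\cong S$ for infinitely many $\xi\in\Pic^0(C)$. The same then holds for the zeroth cohomology sheaf of $\sHom_C(S,S)$. This sheaf has positive rank, so taking determinants gives a contradiction.
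\end{proof}

\subsection{Stability conditions on a fibration}

Consider the manifold
\[
\cM=\{(\tau,Z)\in\Stab(\bD_0)\times\Lambda^\vee:\ Z|_{\Lambda_0}=Z_\tau\}.
\]
Its projection to $\Lambda^\vee$ is a local homeomorphism.

\begin{definition}
A point $(\tau,Z)\in\cM$ is \emph{positive} if $\im\big(e^{-i\pi\psi}Z(F)\big)<0$ for every $\psi$ and every family $F$ of phase $\psi$. Let $\cU$ be the largest open subset of $\cM$ such that each of its points with $Z$ rational is positive and has $\tau$ spreading out.
\end{definition}

Let $(\tau,Z)$ be positive, with $\tau$ spreading out. For a filtration as in Proposition \ref{pro:HN} write $Z(G_j)=\alpha_j+i\beta_j$ and $\Sigma_k=\beta_1+\dots+\beta_k$. If $0<\psi_j<1$, then $\alpha_j\ge\beta_j\cot\pi\psi_j$, with equality exactly when $G_j$ is torsion. We shall use summation by parts: if $c_1\le\dots\le c_m$ and all $\Sigma_k\le0$, then
\begin{equation}\label{eq:abel}
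\sum_jc_j\beta_j=\sum_{k<m}(c_k-c_{k+1})\Sigma_k+c_m\Sigma_m\ \ge\ c_m\Sigma_m.
\end{equation}

\begin{proposition}\label{pro:constr}
Let $(\tau,Z)$ be positive, with $Z$ rational and $\tau$ spreading out. Then there is an invariant pre-stability condition $\sigma$ with central charge $Z$ and $\rho(\sigma)=\tau$.
\end{proposition}
\begin{proof}
Let $\cA=\cA_1$, $d=\im Z$ and $r=\im Z\circ N$. By Proposition \ref{pro:HN} we have $r\ge0$ on $\cA$. If $r(E)=0$, the factors of $E$ are torsion objects or families of phase one. Then $d(E)\ge0$, with equality only for $E\in\cQ(1)$.

Let $\cT\subset\cA$ consist of the objects all of whose quotients have $d>0$ or lie in $\cQ(1)$. It contains the objects with $r=0$. It is closed under quotients and extensions, so it belongs to a torsion pair $(\cT,\cF)$ in the noetherian category $\cA$. We have $d\le0$ on $\cF$. Otherwise take $G\in\cF$ with $d(G)>0$ and $r(G)$ minimal. It has a quotient with $d\le0$ and $r>0$, and the kernel contradicts minimality.

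Filter a nonzero $G\in\cF$ as in Proposition \ref{pro:HN}. The subobject $G_1$ has $r>0$, so it is a family and $\psi_1<1$. Also all $\Sigma_k\le0$. Let $c(G)$ be the largest value of $\cot\pi\psi_j$ among the families. It equals $\cot\pi\phi^-(G|_x)$ for almost all $x$. Put $c_j=\min(\cot\pi\psi_j,c(G))$. Torsion factors have $\beta_j>0$, so $\alpha_j\ge c_j\beta_j$ for all $j$, strictly for $j=1$. By \eqref{eq:abel},
\begin{equation}\label{eq:bound}
\re Z(G)>c(G)\,d(G).
\end{equation}
Hence $Z$ is a stability function on the tilt $\cB=\langle\cF[1],\cT\rangle$.

We show that $\cB$ is noetherian. Let $K_1\subset K_2\subset\dots\subset E$ in $\cB$. As $d$ is discrete, after passing to a quotient of $E$ we may assume $d(K_j)=0$. Then $H^0(K_j)\in\cQ(1)$, where cohomology is taken for $\cA$. For large $j$, the subobjects $H^{-1}(K_j)\subset H^{-1}(E)$ and the images of $H^0(K_j)\to H^0(E)$ do not depend on $j$. So $H^0(E/K_j)$ is fixed, and $R_j=H^{-1}(E/K_j)\in\cF$ contains a fixed subobject with torsion quotient. Either the $R_j$ vanish, or $c(R_j)$ and $d(R_j)$ are constant. By \eqref{eq:bound}, the real numbers
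\[
Z(K_j)=Z(E)-Z(H^0(E/K_j))+Z(R_j)
\]
are bounded below. They lie in a discrete set and decrease at every strict inclusion, so the chain stabilizes.

Thus $(Z,\cB)$ defines a pre-stability condition $\sigma$, which is invariant by construction. The heart of $\rho(\sigma)$ contains $\cQ((0,1])$, so $\rho(\sigma)=\tau$.
\end{proof}

To obtain the support property, we test the semistable objects of $\sigma$ against the other positive points.

\begin{lemma}\label{lem:key}
Let $\sigma=(Z,\cP)$ be an invariant pre-stability condition, and let $\cQ$ be the slicing of $\rho(\sigma)$. Let $(\tau',Z')$ be positive, with $\tau'$ spreading out. Assume that
\[
\im(e^{-i\pi\phi}Z')=\im(e^{-i\pi\phi}Z),\qquad \cQ'((\phi,\phi+1])=\cQ((\phi,\phi+1]).
\]
Then $Z'(E)/Z(E)\ge0$ for every nonzero $E\in\cP(\phi)$.
\end{lemma}
\begin{proof}
Filter $E$ by Proposition \ref{pro:HN} for $\tau'$, and then rotate everything so that $\phi=0$. The assumptions give $\cQ'(1)=\cQ(1)$, hence $\cQ'(I)=\cQ(I)$ for all intervals $I$ with integral or infinite endpoints. So, by Lemma \ref{lem:res} (3), for every integer $n$
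\[
\psi_j\le n\ \Rightarrow\ G_j\in\cP(\le n),\qquad \psi_j\ge n\ \Rightarrow\ G_j\in\cP(\ge n-1),
\]
and likewise with strict inequalities.

Let $R_k$ be the cone of $E_k\to E$. If $\psi_j\le1$ for all $j>k$, then $R_k[-1]$ and $E_k$ lie in $\cP(\le0)$. If $\psi_j\ge0$ for all $j\le k$, then $E_k[1]$ and $R_k$ lie in $\cP(\ge0)$. When $k$ is the number of phases greater than one, we get $E_k\in\cP(>0)\cap\cP(\le0)=0$. When $k$ is the number of nonnegative phases, we get $R_k=0$ in the same way. Discarding these two ends, we may assume that all $\psi_j\in[0,1]$. Then $E_k\in\cP([-1,0])$ for all $k$. Writing $Z'(G_j)=\alpha_j+i\beta_j$, we have $\Sigma_k=\im Z(E_k)\le0$ and $\Sigma_m=0$.

The factors of phase one come first and have $\beta_j\ge0$, strictly for families. So they are torsion and lie in $\cP(1)$. As $E_k\in\cP(\le0)$, there are none. The factors of phase zero come last and have $\beta_j\le0$, strictly for families. Their sum is some $-\Sigma_k\ge0$, so they are torsion, with $\beta_j=0$ and $\alpha_j>0$. For the remaining factors, \eqref{eq:abel} with $c_j=\cot\pi\psi_j$ gives $\sum\alpha_j\ge0$.
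\end{proof}

\begin{theorem}\label{thm:fib}
The map $\iota:\sigma=(Z,\cP)\mapsto(\rho(\sigma),Z)$ is a biholomorphism $\Stab(\bD)\cong\cU$. All points of $\cU$ are positive.
\end{theorem}
\begin{proof}
The map $\iota:\Stab(\bD)\to\cM$ is continuous and preserves central charges, so it is a local biholomorphism. If $\iota(\sigma)=\iota(\sigma')$, then Lemma \ref{lem:res} (1) and (3) give the hypothesis of Lemma \ref{lem:comp}. So $\iota$ is an open embedding.

Let $(\tau,Z)=\iota(\sigma)$. A family $F$ of phase $\psi$ lies in $\cP([\psi-1,\psi])$, so $\im(e^{-i\pi\psi}Z(F))\le0$. For small $\ee>0$ the point $(\tau,Z+i\ee Z\circ N)$ is also in the image. Therefore
\begin{equation}\label{eq:unif}
\im\big(e^{-i\pi\psi}Z(F)\big)\le-\ee\,|Z(F|_x)|
\end{equation}
for all families. So the image consists of positive points. By Proposition \ref{pro:spread} it lies in $\cU$.

Conversely, let $u\in\cU$. Choose a neighbourhood $\cU'\subset\cU$ which projects homeomorphically onto a ball of radius $2\ee$ centred at the image of $u$. Choose a rational $(\tau,Z)\in\cU'$ at distance less than $\ee$ from $u$, and let $\sigma$ be given by Proposition \ref{pro:constr}. Let $0\ne E\in\cP(\phi)$, and let $V:\Lambda\to\QQ$ be linear with $|Z(E)|\,\|V\|<\ee$. Then $Z'=Z-Z(E)V$ defines a rational point $(\tau',Z')\in\cU'$. By Remark \ref{rmk:facts} (b), Lemma \ref{lem:key} applies and gives $V(E)\le1$. Since $V$ is arbitrary,
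\[
\|v(E)\|\le|Z(E)|/\ee.
\]
So $\sigma\in\Stab(\bD)$, and the ball of radius $\ee$ about $Z$ lifts to $\Stab(\bD)$. By uniqueness of lifts to $\cM$, the image of this lift under $\iota$ lies in $\cU'$ and contains $u$.
\end{proof}

\begin{corollary}\label{cor:convex}
An open subset of $\cM$ which consists of positive points and lies over the image of $\rho$ is contained in $\cU$. The fibres of $\cU\to\Stab(\bD_0)$ are convex.
\end{corollary}
\begin{proof}
A nonempty fibre over a rational $\tau$ is open in an affine space defined over $\QQ(i)$. So it has a rational point, and $\tau$ spreads out. This gives the first assertion.

Let $(\tau,Z_0),(\tau,Z_1)\in\cU$. For small $U\in\Lambda^\vee$, let $\tau_U$ be the deformation of $\tau$ by $U|_{\Lambda_0}$. Both points $(\tau_U,Z_j+U)$ lie in $\cU$, and positivity is a convex condition. So the first assertion applies to the open set of points $(\tau_U,(1-s)Z_0+sZ_1+U)$, with $s\in[0,1]$.
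\end{proof}

\section{Products with curves of positive genus}\label{sec:prod}

We keep the notation of \S\ref{sub:const}, and give $\bT_C$ the K\"unneth lattice.

\begin{theorem}\label{thm:product}
Let $\bT$ be an admissible subcategory of the derived category of a smooth projective variety, and let $g(C)\ge1$. For every $(\tau,W)\in T^+\Stab(\bT)$ there is a unique stability condition on $\bT_C$ with central charge
\[
Z(E)=Z_\tau(p_*E)-W(i_x^*E)
\]
such that the functors $i_{x*}$ take $\tau$-semistable objects to semistable objects of the same phase. Every stability condition on $\bT_C$ arises in this way, and there are biholomorphisms
\[
\Stab(\bT_C)\ \cong\ T^+\Stab(\bT)\ \cong\ B\Stab(\bT).
\]
In particular $\Stab(\bT_C)$ is homotopy equivalent to $\Stab(\bT)$.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:const} and the density of rational points, $\cU$ lies over the constant stability conditions, which we identify with $\Stab(\bT)$. The points of $\cM$ over these are the pairs $(\tau,W)$, with $Z(a,b)=Z_\tau(b)-W(a)$. By Theorem \ref{thm:fib} and Proposition \ref{pro:ball}, it is enough to show that $\cU=T^+\Stab(\bT)$.

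Let $(\tau,W)\in\cU$, and let $M$ be a line bundle on $C$ with $\chi(M)=0$. For a $\tau$-semistable $A\in\bT$, the object $A\boxtimes M$ is a family with central charge $-W(A)$. So \eqref{eq:unif} gives $\im(W(A)/Z_\tau(A))\ge\ee$, with $\ee$ independent of $A$.

Conversely, let $(\tau,W)\in T^+\Stab(\bT)$ be rational. Then $\tau$ spreads out. Let $F$ be a family of phase $\psi$ and class $(a,b)$. Since $F\in\cA_\psi$, we have $p_*F(nx)\in\cQ((\psi-1,\psi])$ for $n\gg0$. This object has class $b+na$, and $Z_\tau(a)$ has phase $\psi$. Hence $\im(e^{-i\pi\psi}Z_\tau(b))\le0$, which is the positivity lemma of \cite{BM14}. As $a$ is the class of a semistable object, $\im(e^{-i\pi\psi}W(a))>0$. So the point is positive. Since $T^+\Stab(\bT)$ is open, it is contained in $\cU$.

Finally, the ball bundle retracts onto its zero section.
\end{proof}

\begin{corollary}\label{cor:poly}
For curves $C_1,\dots,C_n$ of positive genus and the K\"unneth lattice $\Gamma^{\oplus2^n}$,
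\[
\Stab(\bT_{C_1\times\dots\times C_n})\ \cong\ \Disc^n\Stab(\bT).
\]
\end{corollary}
\begin{proof}
The isomorphism $\Stab(\bT_C)\cong\Disc^1\Stab(\bT)$ is linear on central charges, and $\Disc^1\Disc^{n-1}=\Disc^n$. Apply induction, with $\bT$ replaced by $\bT_{C_1\times\dots\times C_{n-1}}$.
\end{proof}

\subsection{The full numerical lattice}

Now let $\Gamma=\Knum(\bT)$. Let $\Xi$ be the kernel of $\Knum(\bT_C)\to\Gamma\oplus\Gamma$, and write $\Stab_{\rm num}(\bT_C)$ for the stability manifold with lattice $\Knum(\bT_C)$. For this lattice too, $p_*$ identifies $\Lambda_0$ with $\Gamma$. So, as above, we have a map $\rho:\Stab_{\rm num}(\bT_C)\to\Stab(\bT)$.

\begin{remark}\label{rmk:xi}
If $\Xi=0$, then Theorem \ref{thm:product} describes $\Stab_{\rm num}(\bT_C)$. This is so when $\bT$ has a complete exceptional collection. By the K\"unneth formula and Riemann--Roch, it is also so for $\bT=D(Y)$ when $H^{\rm odd}(Y,\QQ)\otimes H^1(C,\QQ)$ contains no nonzero Hodge class. The last condition holds for every $C$ if $H^{\rm odd}(Y,\QQ)=0$. For any $Y$, it holds for a very general $C$ of given genus, since $H^{\rm odd}(Y,\QQ)$ has finitely many simple summands.
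\end{remark}

Following \cite{HLR}, we say that $\tau$ has a \emph{mass--Hom bound} if for every $A$ there is a constant $\kappa_A$ with $\dim\Hom(A,B)\le\kappa_A\,m_\tau(B)$ for all $B$. This depends only on the component of $\tau$. Such $\tau$ exist on every smooth projective variety \cite{LLL,Che}.

\begin{lemma}\label{lem:mass}
Let $\tau\in\Stab(\bT)$ be rational, and let $\sigma\in\Stab(\bT_C)$ correspond to $(\tau,iZ_\tau)$. Then $m_\tau(p_*E(nx))\le\kappa_n\,m_\sigma(E)$ for all $E$, with constants $\kappa_n$ independent of $E$.
\end{lemma}
\begin{proof}
Let $0\neq A\in\cQ(\psi)\subset\bT$, let $M$ be a line bundle on $C$, and write $\chi(M)=\cot\pi\theta$ with $0<\theta<1$. We claim that $A\boxtimes M\in\cP(\psi-\theta)$. After multiplying by an element of $\QQ(i)$ we have $\psi=\theta$. By uniqueness, $\sigma$ is the stability condition constructed in Proposition \ref{pro:constr}, whose notation we use. Then $d(A\boxtimes M)=0$, and we need $A\boxtimes M\in\cF$. This object has no torsion subobject in $\cA$, so it suffices to show $d(G)\le0$ for every subobject $G$. Let $v(G)=(a,b)$, so that $d(G)=\im Z_\tau(b)-\re Z_\tau(a)$.

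For general $x$ we have $i_x^*G\subset A$, so $\re Z_\tau(a)\ge\chi(M)\im Z_\tau(a)$. Next, $p_*\cA\subset\cQ((-1,1])$, by the triangle $F\to F(D)\to F\otimes\cO_D$ for $F\in\cA$ and a general $D\in|L^n|$ with $n\gg0$. Choose a line bundle $M'$ with $M\otimes M'$ acyclic, and let $R=(A\boxtimes M)/G$. Then $p_*(G\otimes M')\cong p_*(R\otimes M')[-1]$ lies in $\cQ((-1,0])$. Its class is $b-\chi(M)a$, so $\im Z_\tau(b)\le\chi(M)\im Z_\tau(a)$. This proves the claim.

Write $\lesssim$ for an inequality up to a factor independent of $E$. The twists of $\sigma$ by line bundles of $C$ lie over $\tau$, hence in the component of $\sigma$. So $m_\sigma(E(nx))\lesssim m_\sigma(E)$ for each $n$, and $m_\tau(i_x^*E)=m_\sigma(E|_x)\lesssim m_\sigma(E)$. By this and subadditivity, it is enough to treat $n=g$ and $E\in\cP(\phi)$.

Put $P_\pm=p_*E(\pm gx)$. By adjunction, the claim for $M=\cO(gx)$ and $M=\omega_C(-gx)$ gives $P_-\in\cQ(\le\phi+\frac14)$ and $P_+\in\cQ(\ge\phi-\frac14)$. The cone $P$ of $P_-\to P_+$ is an extension of $2g$ copies of $i_x^*E\in\cQ([\phi,\phi+1])$. So $m_\tau(P)\lesssim m_\sigma(E)$ and $P_+\in\cQ([\phi-\frac14,\phi+1])$.

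For the heart $\cQ((\phi+\frac14,\phi+\frac54])$, the map $H^0(P_+)\to H^0(P)$ is injective. Hence the HN factors of $P_+$ of phase at least $\phi+\frac12$ have total mass at most $\sqrt2\,m_\tau(P)$. The other factors have phases in an interval of length $\frac34$. Their total mass is therefore $\lesssim|Z_\tau(P_+)|+m_\tau(P)$, and $|Z_\tau(P_+)|\lesssim\|v(E)\|\lesssim m_\sigma(E)$.
\end{proof}

\begin{theorem}\label{thm:full}
The image $S$ of $\rho:\Stab_{\rm num}(\bT_C)\to\Stab(\bT)$ is a union of connected components, and it contains every stability condition with a mass--Hom bound. The locus $Z|_\Xi=0$ is the part of $T^+\Stab(\bT)$ over $S$, and $\rho$ is a homotopy equivalence onto $S$.
\end{theorem}
\begin{proof}
A point $\sigma\in\Stab(\bT_C)$ lies in $\Stab_{\rm num}(\bT_C)$ exactly when the norm of the numerical class of an object is bounded by a multiple of its mass. This depends only on the component of $\sigma$. By Theorem \ref{thm:product}, the locus $Z|_\Xi=0$ is therefore the part of $T^+\Stab(\bT)$ over a union of components $S'\subset S$.

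We show that $S'=S$, using Theorem \ref{thm:fib} for the full lattice. Choose $h:C\to\PP^1$ finite, of degree $k+1$. The ideal of the diagonal in $C\times_{\PP^1}C$ is finite and flat of rank $k$ over both factors. The functor $\Psi$ that it defines on $\bT_C$ thus takes families to families of the same phase, and acts by $k$ on $\Lambda_0$. On classes we have $1+\Psi=h^*h_*$. This operator kills $\Xi$, since a numerical class in $\bT_{\PP^1}=\langle\bT\boxtimes\cO(-1),\bT\boxtimes\cO\rangle$ is determined by its K\"unneth components.

Let $(\tau,Z)\in\cU$, and put $Z^\flat=(Z+Z\circ\Psi)/(k+1)$. This extends $Z_\tau$ and vanishes on $\Xi$. For $(\tau',Z')\in\cM$ near $(\tau,Z^\flat)$, set
\[
Z_2=Z+Z'-Z^\flat,\qquad Z_1=(k+1)Z'-Z_2\circ\Psi.
\]
Both $(\tau',Z_j)$ are points of $\cM$ near $(\tau,Z)$, so they lie in $\cU$ and are positive. Since $(k+1)Z'=Z_1+Z_2\circ\Psi$, the point $(\tau',Z')$ is positive too. By Corollary \ref{cor:convex}, $(\tau,Z^\flat)\in\cU$. So $\tau\in S'$.

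Now $\rho$ has convex fibres and the section $\tau\mapsto(\tau,iZ_\tau)$ over $S$. So it is a homotopy equivalence onto $S$.

Finally, let $\tau$ have a mass--Hom bound. We may assume that it is rational, and take $\sigma$ as in Lemma \ref{lem:mass}. The objects $G$ with $\dim\Hom(G,-)\lesssim m_\sigma(-)$ form a thick subcategory. It contains all $A\boxtimes\cO(nx)$, so it is $\bT_C$. We conclude as in \cite{Che}. For fixed $G$ and semistable $E$, Serre duality bounds the number of $j$ with $\Hom^j(G,E)\ne0$ independently of $E$. So $|\chi(G,E)|\lesssim|Z(E)|$, which is the support property for $\Knum(\bT_C)$.
\end{proof}

\section{Examples}\label{sec:ex}

Let $Y$ be a point. An element of $T^+\Stab(Y)$ is an oriented real basis of $\CC$, together with a choice of argument for its first vector. These form a free orbit of $\widetilde{GL^+(2,\RR)}$, as in \cite[Theorem 2.7]{Mac}. This case already shows that $g\ge1$ is needed, because $\Stab(\PP^1)\cong\CC^2$ \cite{Oka}.

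Next let $Q$ be a finite connected quiver without oriented cycles. Its derived category $D(Q)$ is admissible in that of a smooth projective variety \cite{Orl}, and $D(Q)_C$ is the derived category of representations of $Q$ in $\mathrm{Coh}(C)$.

\begin{corollary}
For every curve of positive genus, $\Stab_{\rm num}(D(Q)_C)\cong B\Stab(D(Q))$. This manifold is connected. It is contractible if $Q$ is a Dynkin quiver, and simply connected if $Q$ is the quiver $P_n$ with two vertices and $n$ parallel arrows.
\end{corollary}
\begin{proof}
Use Theorem \ref{thm:product} and Remark \ref{rmk:xi}. The three properties of $\Stab(D(Q))$ are proved in \cite{OW}, \cite{QW} and \cite[Theorem 4.5]{Mac} respectively.
\end{proof}

The case $P_1$ is that of holomorphic triples \cite{MRR}, and $P_2$ is that of $\PP^1\times C$ \cite{DV}. Linear quivers give holomorphic chains of any length.

\begin{example}
Let $n\ge2$. In the notation of \cite[\S4]{Mac}, $\Stab(P_n)$ is covered by the sets $\Theta_k$ on which the exceptional objects $S_k$ and $S_{k+1}$ are stable, and any two of these meet in the same orbit $O_{-1}$.

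For $\tau\in\Theta_k\setminus O_{-1}$ there are no other stable objects, up to shifts. So the fibre of $\Stab(D(P_n)_C)$ over $\tau$ is $\HH^2$, with coordinates $W(S_j)/Z_\tau(S_j)$ for $j=k,k+1$.

For $\tau\in O_{-1}$, the closure of the union of the lines spanned by stable classes consists of the lines $\RR[S_j]$ and the cone $a_0^2+a_1^2\le na_0a_1$ of imaginary roots \cite{Kac,Kin}. The fibre is then the set of $W$ for which the quadratic form $\im(W\overline{Z_\tau})$ is positive on all nonzero vectors of this set.
\end{example}

\begin{example}
Let $Y$ be any surface with $H^1(Y,\cO_Y)=0$. It has no odd rational cohomology, so for every curve of positive genus the full numerical stability manifold of the threefold $Y\times C$ is $B\Stab(Y)$. For instance, the principal component of $\Stab(\PP^2)$ is contractible \cite{Li17}, so the component of $\Stab(\PP^2\times C)$ lying over it is contractible too.
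\end{example}

\end{document}
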